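# A stable homotopy type for $\mathfrak{sl}_N$ Khovanov–Rozansky homology

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $N$ and every oriented link coloured by exterior powers, we construct finite spectra, one for each quantum degree, which are link invariants and whose cohomology is integral $\mathfrak{sl}_N$ Khovanov–Rozansky homology. No prime is inverted. The main step is to lift the graded 2-category of singular Soergel bimodules to the sphere spectrum.

## 1. Introduction

Lipshitz and Sarkar [LS] refined Khovanov homology to a finite spectrum. The corresponding problem for the $\mathfrak{sl}_N$ homology $KR_N$ of Khovanov and Rozansky [KR] has been open for $N\ge3$. To my knowledge the best previous results are these.

- For $N=2$, Hu–Kriz–Kriz [HKK] and Lawson–Lipshitz–Sarkar [LLS] gave further constructions. Krushkal–Wedrich [KW] gave one using $\mathfrak{gl}_2$ foams, as a step towards general $N$.
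- Jones–Lobb–Schütz [JLS] attach a spectrum to a *matched diagram*. Not every link has such a diagram, and they do not prove independence of the diagram for $N\geq 3$.
- Hu–Kriz–Somberg [HKS] construct a link invariant under a *large prime hypothesis*.
- Kitchloo [Kit] constructs a filtered equivariant spectrum. Link homology appears there as the $E_2$-page of a spectral sequence, not as the cohomology of the spectrum.

We use the integral coloured theory of Queffelec–Rose [QR] and Robert–Wagner [RW].

**Theorem A.** *Let $N\ge2$. To each oriented link $L$ coloured by exterior powers one can assign finite spectra $\mathcal X^j_N(L)$, $j\in\mathbb Z$, whose homotopy types are isotopy invariants. Put $\mathcal X_N=\bigvee_j\mathcal X^j_N$. Then:*

1. *$H^i(\mathcal X_N^j(L);\mathbb Z)\cong KR_N^{i,j}(L)$. For the closure of an uncoloured braid, $\mathcal X_N(L)$ has a cell structure whose cellular cochain complex is the Khovanov–Rozansky complex.*
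2. *As graded spectra, $\mathcal X_N(L\sqcup L')\simeq\mathcal X_N(L)\wedge\mathcal X_N(L')$, and the reversed mirror image of $L$ gives the Spanier–Whitehead dual.*
3. *A movie of a cobordism from $L$ to $L'$ gives a map $\mathcal X_N(L')\to\mathcal X_N(L)$ inducing the usual map on $KR_N$.*
4. *For each $N\ne3$ and each $k\geq1$, the operation $\mathrm{Sq}^k$ is nonzero for some coloured link. In particular these spectra are not always wedges of Moore spectra.*

**Theorem B.** *For every $n$, the graded 2-category of singular Soergel bimodules for $GL_n$ over $\mathbb Z$ lifts to the sphere spectrum $\mathbb S$.*

Evidence for lifts of this kind was given in [DGLM]. I do not prove that $\mathcal X_2$ is the Lipshitz–Sarkar spectrum, or that the map in (3) is independent of the movie.

**Method.** Kitchloo's idea is to realise products of Soergel bimodules by the *spaces of broken symmetries* $K_{i_1}\times_T\cdots\times_TK_{i_k}$, with their multiplication maps to $U(n)$. Here the $K_i$ are the minimal Levi subgroups. Being topological, this structure exists over $\mathbb S$.

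We also work topologically, but use sheaves with $T$-monodromy in place of $T$-equivariance, as in [Tay, EE]. This moves the polynomial variables to homotopical degree zero, and the winding number of the determinant supplies the quantum grading. The price is that the variables become invertible (§5). We undo the inversion by a Hartogs-type extension (§6), whose obstructions vanish for degree reasons (§§3–4). Links are treated in §7.

## 2. Conventions and quoted results

Everything is graded by $\frac12\mathbb Z$, and $q^d$ raises degrees by $d$. Variables have degree 1, so the quantum degree is twice the degree. *Non-negative* means zero in negative degrees. *Discrete* means concentrated in homological degree 0. Graded mapping spectra are written HOM and END.

Additive $\infty$-categories are idempotent complete and have grading shifts. We write $\operatorname{Mod}\mathcal C\supset\operatorname{Perf}\mathcal C$ for modules and perfect modules. For an ordinary category, $\operatorname{Perf}\mathcal C=K^b(\mathcal C)$. By the Hurewicz theorem, a bounded-below module over a connective ring or additive $\infty$-category is zero, connective or perfect if its base change to $\pi_0$ is.

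For a full subcategory $\mathcal I\subset\mathcal C$, the mapping spectrum from $A$ to $B$ in $\operatorname{Perf}\mathcal C/\operatorname{Perf}\mathcal I$ is
$$\operatorname{cofib}\Big(\int^{X\in\mathcal I}\mathrm{HOM}(X,B)\otimes\mathrm{HOM}(A,X)\to\mathrm{HOM}(A,B)\Big).\tag{1}$$
For $A,B\in\mathcal C$ it is connective and commutes with base change.

### Soergel bimodules

Let $R=\mathbb Z[x_1,\dots,x_n]$, $W=S_n$, and $O=O_n=R^W=\mathbb Z[e_1,\dots,e_n]$. For a composition $\lambda$ of $n$, put $R^\lambda=R^{W_\lambda}$ and $\ell_\lambda=\sum\binom{\lambda_i}2$.

The monoidal category $\mathcal H_n$ is generated by the bimodules $B_s=R\otimes_{R^s}R$ for simple reflections $s$. The multiplication $B_s\to R$ is called the *dot*. Products of length at most $\binom n2$ generate $\mathcal H_n$ additively.

Let $r_\lambda={}_{R^\lambda}R_R$ and $i_\lambda={}_RR_{R^\lambda}$. The category $\mathcal B_n(\lambda,\mu)$ of singular Soergel bimodules consists of the summands of $r_\lambda Bi_\mu$ with $B\in\mathcal H_n$. We view the 2-category as one monoidal category $\mathcal B_n=\bigoplus\mathcal B_n(\lambda,\mu)$, with unit $\bigoplus 1_\lambda$. It is $O$-linear, and $\mathcal H_n$ is its corner at $(1^n)$. A superscript $\pm$ means that $e_n$ is inverted. The following facts are standard and hold over $\mathbb Z$.

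**(S1)** Each $X\in\mathcal B_n(\lambda,\mu)$ has a right adjoint $X^R=\operatorname{Hom}_{R^\lambda}(X,R^\lambda)$ and a left adjoint $X^L=\operatorname{Hom}_{R^\mu}(X,R^\mu)$. Since $R^\lambda$ is Frobenius over $O$ with trace of degree $\ell_\lambda-\binom n2$, there is a natural isomorphism $X^R\cong q^{\ell_\mu-\ell_\lambda}X^L$. The bimodule $i_\lambda r_\lambda$ is a summand of a product of $B_s$ with $s\in W_\lambda$.

**(S2)** [KL, QR, Wed] Allow zero parts. The ladder bimodules $E_i,F_i$ change $\lambda$ by $\pm(\varepsilon_i-\varepsilon_{i+1})$ and categorify the $\mathfrak{gl}_n$ commutation relations. Thus $E_iF_j\cong F_jE_i$ for $i\ne j$, and one of $E_iF_i1_\lambda$, $F_iE_i1_\lambda$ is the sum of the other and $|\lambda_i-\lambda_{i+1}|$ shifts of $1_\lambda$. The Rickard complexes, which exchange adjacent parts, are invertible and slide past merges and splits.

**(S3)** [LW; ARV and Abe for integral coefficients] Let $\Delta_s=\operatorname{fib}(B_s\to R)$ and $\nabla_s=\Delta_s^{-1}$ in $K^b(\mathcal H_n)$. Define $\Delta_w,\nabla_w$ by reduced words. Then $\mathrm{HOM}(\Delta_v,\nabla_w)$ vanishes for $v\neq w$, and is discrete and free of rank one over $R$ for $v=w$. The cone of its generator is built from the $\Delta_u$ with $u<w$. The object $B_s\Delta_w$ is an extension of grading shifts of $\Delta_w$ and $\Delta_{sw}$, and similarly on the right.

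### The monodromic Hecke category

**(EE)** [EE, extending Tay] Let $G=GL_n(\mathbb C)$, with Borel subgroup $B$ and unipotent radical $U$. Consider complexes of abelian sheaves on $G/U$ that are locally constant on $B$-orbits, with stalks perfect over $R^\pm=\mathbb Z[\pi_1T]$. Under convolution, they form a monoidal category equivalent to bounded complexes of ungraded Soergel bimodules over $R^\pm$. Monodromy gives the $R^\pm$-action. The tilting sheaf $T_s$ goes to $B_s$.

The sheaf $T_s$ is an extension of the unit by the $!$-extension of the free local system on $BsB/U$. The map $T_s\to1$ generates $\operatorname{Hom}(T_s,1)$, so we may arrange that it goes to the dot.

### Link complexes

**(QR)** [QR, §§3–4, especially Theorem 4.8] Fix $N$, and put $n=mN$ and $\Lambda=(N^m)$. Slice a link diagram $D$ into cups, caps and crossings. Label a strand of colour $a$ by $a$ or $N-a$ according to its direction, and pad on the left with parts $N$.

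For large $m$, each cup or cap gives a ladder and each crossing gives a shifted Rickard complex. Their product is $C_m(D)\in K^b\mathcal B_n(\Lambda,\Lambda)$, and $C_{m+1}(D)=1_{(N)}\boxtimes C_m(D)$. We use the usual shifts that remove the dependence on framing.

Isotopic tangles give homotopy equivalent complexes of foams. Foams map to the quotient $\bar{\mathcal B}_n$ of $\mathcal B_n$ by all $1_\lambda$ having a part greater than $N$ (see also [Wed]). So the equivalences hold in $\bar{\mathcal B}_n$ too.

In the foam category, every closed web is a sum of shifts of $1_\Lambda$, and $\mathrm{END}(1_\Lambda)$ is non-negative with degree-zero part $\mathbb Z$. Hence there is only one graded additive functor from closed webs to graded groups with $1_\Lambda\mapsto\mathbb Z$, namely $\mathrm{HOM}(1_\Lambda,-)\otimes_{\mathrm{END}(1_\Lambda)}\mathbb Z$. It produces the Khovanov–Rozansky complex.

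## 3. Deformation theory

Let $k$ range over connective $E_\infty$-rings with $\pi_0k=\mathbb Z$. Call a space-valued functor $F$ of $k$ a *deformation problem* if:

- $F(\mathbb Z)$ is contractible;
- $F$ preserves pullback squares of such rings;
- $F(\mathbb S)=\lim F(\tau_{\le j}\mathbb S)$.

For a finite abelian group $M$, the spaces $F(\mathbb Z\oplus\Sigma^jM)$, $j\geq1$, are then the spaces $\Omega^\infty\Sigma^jT_F(M)$ of a spectrum $T_F(M)$.

**Lemma 3.1.** *Let $F\to G$ be a map of deformation problems. Suppose $T(M)=\operatorname{fib}(T_F(M)\to T_G(M))$ is connective for all finite $M$. Then the fibres of $F(\mathbb S)\to G(\mathbb S)$ are nonempty and connected.*

*Proof.* For $j\ge1$ we have $\tau_{\le j}\mathbb S=\tau_{\le j-1}\mathbb S\times_{\mathbb Z\oplus\Sigma^{j+1}\pi_j\mathbb S}\mathbb Z$. So the fibre $\Phi_j$ at stage $j$ is the fibre of a map $\Phi_{j-1}\to\Omega^\infty\Sigma^{j+1}T(\pi_j\mathbb S)$. The target is $j$-connected, so $\Phi_j\to\Phi_{j-1}$ has $(j-1)$-connected fibres. Pass to the limit. ∎

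Let $\mathcal C$ be an ordinary graded additive monoidal category with torsion-free morphism groups. Assume it has an additive generator whose endomorphism ring is finite over a finitely generated central subring. All categories that we deform are of this kind.

Let $\operatorname{Lift}_{\mathcal C}(k)$ be the space of graded $k$-linear additive monoidal $\infty$-categories $\mathbb C$ with an equivalence $\mathbb C\otimes_k\mathbb Z\simeq\mathcal C$. Such a $\mathbb C$ has homotopy category $\mathcal C$. A *lift* is a point of $\operatorname{Lift}_{\mathcal C}(\mathbb S)$.

This is a deformation problem. Indeed, connective modules satisfy patching along the pullback squares above [SAG, 16.2.0.2] and converge along Postnikov towers. Apply this to mapping spectra. Since base change does not alter homotopy categories, the same two properties hold for additive categories, and hence for algebra objects among them.

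Lifts can be restricted to full monoidal subcategories and to corners $\epsilon\mathcal C\epsilon$, where $\epsilon$ is a summand of the unit. They can also be localised at a central element $z\in\mathrm{END}_{\mathcal C}(1)$, by killing the ideal generated by $\operatorname{cofib}(z)$. That object commutes with the objects of the lift, so the new mapping spectra are $\mathrm{HOM}[z^{-1}]$. These operations are functorial and commute with tensor products of categories.

Let $\mathcal Z(\mathcal C)$ be the Drinfeld centre of $\operatorname{Mod}\mathcal C$, that is, its category of bimodule endofunctors. Put $\operatorname{Def}(\mathcal C)=\mathrm{END}_{\mathcal Z(\mathcal C)}(1)$. This is a derived Davydov–Yetter complex (compare [GHS, PT]). The bar resolution gives
$$\operatorname{Def}(\mathcal C)=\operatorname{Tot}_{p\geq0}\;CC^*\big(\mathcal C^{\otimes p};\ \mathrm{HOM}(m_p-,m_p-)\big),\tag{2}$$
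where $CC^*$ denotes Hochschild cochains and $m_p$ is the $p$-fold product.

**Lemma 3.2.** *The tangent spectrum of $\operatorname{Lift}_{\mathcal C}$ is*
$$\Sigma^3\operatorname{fib}\big(\operatorname{Def}(\mathcal C)\to\mathrm{END}_{\mathcal C}(1)\big)_0\otimes^L M,$$
*where the subscript denotes the degree-zero part. This is natural for restriction and localisation.*

*Proof.* Algebras embed fully faithfully into pointed module categories [HA, 4.8.5.11]. Therefore the third loop space, at $\mathcal A$, of the space of linear monoidal categories is the fibre of $\operatorname{Aut}_{\mathcal Z(\mathcal A)}(1)\to\operatorname{Aut}_{\mathcal A}(1)$.

Apply this to $\mathcal A=\mathcal C\otimes(\mathbb Z\oplus I)$, with $I$ perfect and connected, and take the fibre over $I=0$. Naturally in $I$, we get
$$\Omega^3\operatorname{Lift}_{\mathcal C}(\mathbb Z\oplus I)=\Omega^\infty\big(\operatorname{fib}(\operatorname{Def}(\mathcal C)\to\mathrm{END}(1))_0\otimes I\big).$$
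Now take $I=\Sigma^jM$. The same calculation applies to deformations of any monoidal functor $\mathcal C\to\mathcal C'$, with the coefficients in (2) taken in $\mathcal C'$. It is natural in source and target, which gives the last assertion. ∎

**Lemma 3.3.**

(a) *If $\mathcal C$ is $O$-linear and $O\to O'$ is a graded étale map, then $\operatorname{Def}(\mathcal C)\otimes_OO'\simeq\operatorname{Def}(\mathcal C\otimes_OO')$.*

(b) *Suppose some $X\in\mathcal C\epsilon$ has a right adjoint with split surjective counit $XX^R\to1$. Then $\operatorname{Def}(\mathcal C)\simeq\operatorname{Def}(\epsilon\mathcal C\epsilon)$.*

*Proof.* (a) Each term of (2) is the Hochschild cohomology, with discrete coefficients, of an algebra whose enveloping algebra is Noetherian. So it commutes with flat base change in the coefficients, and so does the first-quadrant totalisation.

Replacing the source $\mathcal C$ by $\mathcal C\otimes_OO'$ then changes nothing. Indeed, $O'\otimes_OO'$ is the product of $O'$ and a ring supported off the diagonal, while the coefficients are supported on the diagonal.

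(b) Work in module categories. Let $\mu:\mathcal C\epsilon\otimes_{\epsilon\mathcal C\epsilon}\epsilon\mathcal C\to\mathcal C$ be the product, and let $v=X\otimes_{X^RX}X^R$ be the bar construction in its source. The map $\mu(v)\to1$ becomes an equivalence after right multiplication by $X$. Since $1$ is a retract of $XX^R$, it is an equivalence.

As $\mu(y)v\simeq y\mu(v)$, the functor $c\mapsto cv$ is inverse to $\mu$. Thus $\mathcal C\epsilon$ is an invertible bimodule, and restriction identifies the centres. ∎

Taking $X=\bigoplus r_\lambda$ gives $\operatorname{Def}(\mathcal B_n)\simeq\operatorname{Def}(\mathcal H_n)$.

## 4. A vanishing theorem

The first lemma is the highest weight argument of [Cau, QR]. The second is in the spirit of [GHW].

**Lemma 4.1.** *Let $\lambda$ be a partition. Every object of $\mathcal B_n(\lambda,\lambda)$ is a summand of a sum of shifts of $1_\lambda$ and of objects factoring through compositions $\mu$ with $\ell_\mu>\ell_\lambda$.*

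*Proof.* Pad $\lambda$ with zeros to length $n$. Up to shift, $r_\lambda$, $i_\lambda$ and the $B_s$ are words in the $E_i,F_i$. By (S2) and induction, it suffices to treat words $F\cdots FE\cdots E1_\lambda$. A nonempty such word is zero or factors through some $\mu=\lambda+\varepsilon_i-\varepsilon_{i+1}$. There $\ell_\mu-\ell_\lambda=\lambda_i-\lambda_{i+1}+1>0$. ∎

**Lemma 4.2.** *The Hochschild homology of $\mathcal B_n(\lambda,\mu)$ is non-negative.*

*Proof.* List the minimal representatives $d_1,d_2,\dots$ of $W_\lambda\backslash W/W_\mu$ by increasing length. Let $\mathcal T_k$ be the thick subcategory generated by the $r_\lambda\Delta_wi_\mu$ with $w$ in the first $k$ cosets. These subcategories exhaust $K^b\mathcal B_n(\lambda,\mu)$. Hochschild homology takes Verdier sequences to cofibre sequences [Kel], so it suffices to treat $\mathcal T_k/\mathcal T_{k-1}$.

Put $d=d_k$. We have $r_\lambda\Delta_s\simeq q\,r_\lambda$ for $s\in W_\lambda$, and similarly on the right. So the quotient is generated by $P=r_\lambda\Delta_di_\mu$.

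Up to shift, adjunction gives
$$\mathrm{HOM}(r_\lambda\Delta_wi_\mu,\ r_\lambda\nabla_di_\mu)=\mathrm{HOM}(i_\lambda r_\lambda\Delta_wi_\mu r_\mu,\ \nabla_d).$$
By (S1) and (S3), this is discrete and finite projective over $R$. Its rank is the number of pairs $(u,u')\in W_\lambda\times W_\mu$ with $uwu'=d$. In particular $r_\lambda\nabla_di_\mu$ is right orthogonal to $\mathcal T_{k-1}$. By (S3) it is a shift of $P$ modulo $\mathcal T_{k-1}$. Hence, in the quotient, $\mathrm{END}(P)$ is discrete and projective over $O$ of rank $|W||W_\nu|$, where $W_\nu=W_\lambda\cap dW_\mu d^{-1}$.

The permutation $d$ carries the blocks of a composition $\nu'$ to those of $\nu$. By (S2), $r_\nu\Delta_d\simeq Vr_{\nu'}$ for a product $V$ of Rickard complexes. Also $r_{\nu'}i_{\nu'}$ is a sum of $|W_\nu|$ shifts of $1_{\nu'}$. So $P$ is a sum of $|W_\nu|$ shifts of one object $P'$, which factors through $\nu$.

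The endomorphism ring $A$ of $P'$ in the quotient is therefore projective over $O$ of rank $|W|/|W_\nu|$. It receives an $O$-algebra map from the domain $R^\nu$, which has the same rank. That map is an isomorphism over the fraction field of $O$, so $A$ is a domain. Its degrees are bounded below, so it is non-negative. Then so is $HH_*(A)$. ∎

Write $\mathcal Z=\mathcal Z(\mathcal B_n)$. An object $Q\in\mathcal Z$ has components $Q_\lambda\in\operatorname{Mod}\mathcal B_n(\lambda,\lambda)$, with $XQ_\mu\simeq Q_\lambda X$ for $X\in\mathcal B_n(\lambda,\mu)$.

**Proposition 4.3.** *There are compact objects $G_\lambda\in\mathcal Z$ with the following properties.*

(a) *$\mathrm{HOM}(G_\lambda,Q)=q^{\ell_\lambda}\mathrm{HOM}(1_\lambda,Q_\lambda)$. The components of $G_\lambda$ are colimits of objects factoring through $\lambda$.*

(b) *$\mathrm{HOM}(G_\lambda,G_\mu)$ is non-negative.*

(c) *If $\mathrm{HOM}(G_\lambda,Q)=0$ whenever $\ell_\lambda>c$, then $Q_\lambda=0$ for those $\lambda$. In particular the $G_\lambda$ generate $\mathcal Z$.*

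*Proof.* By (S1), $\operatorname{Mod}\mathcal B_n$ is rigid. So its product has a colimit-preserving right adjoint that is a bimodule functor [GR, Ch. 1, §9]. This adjoint sends $1$ to $\int^XX\boxtimes X^R$, as one checks on mapping spectra. Precomposition with it is a left adjoint $L$ of the forgetful functor $\mathcal Z\to\operatorname{Mod}\mathcal B_n$, and
$$L(1_\mu)_\lambda=\int^{X\in\mathcal B_n(\lambda,\mu)}XX^R.$$
Put $G_\lambda=q^{-\ell_\lambda}L(1_\lambda)$. This proves (a), which implies compactness.

For (b), use (S1):
$$\mathrm{HOM}(G_\lambda,G_\mu)=q^{\ell_\lambda-\ell_\mu}\int^X\mathrm{HOM}(X^L,X^R)=\int^X\mathrm{HOM}(X^L,X^L).$$
This is the Hochschild homology of $\mathcal B_n(\mu,\lambda)$, so Lemma 4.2 applies.

For (c), observe that if $Q_\mu=0$ and $XY$ factors through $\mu$, then
$$\mathrm{HOM}(XY,Q_\lambda)=\mathrm{HOM}(Y,X^RQ_\lambda)=\mathrm{HOM}(Y,Q_\mu X^R)=0.\tag{3}$$
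Use descending induction on $\ell_\lambda$. If $\lambda$ is a partition, Lemma 4.1 and (3) show that $Q_\lambda$ is right orthogonal to every object, so $Q_\lambda=0$. Conjugation by Rickard complexes gives the result for rearrangements of $\lambda$. ∎

Write $\Gamma_J$ for derived local cohomology along an ideal $J$.

**Corollary 4.4.** *$\Gamma_{(e_1,\dots,e_n)}\operatorname{Def}(\mathcal H_n)$ vanishes in degrees greater than $-n$.*

*Proof.* Let $G=\bigoplus G_\lambda$. Since $G$ is a compact generator, $1=G\otimes_{\mathrm{END}(G)}\mathrm{HOM}(G,1)$. Both $\mathrm{END}(G)$ and $\mathrm{HOM}(G,1)=\bigoplus q^{\ell_\lambda}R^\lambda$ are non-negative. So the bar construction builds $1$ from the objects $q^dG$ with $d\ge0$.

Let $Q=1\otimes^L_O\mathbb Z\in\mathcal Z$. Then $\mathrm{HOM}(G_\lambda,Q)=q^{\ell_\lambda}R^\lambda\otimes_O\mathbb Z$ has top degree $\binom n2$. Hence $\mathrm{HOM}(1,Q)=\operatorname{Def}(\mathcal H_n)\otimes^L_O\mathbb Z$ vanishes above degree $\binom n2$.

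Finally, $\Sigma^n\Gamma_{(e_1,\dots,e_n)}O$ is a union of finite extensions of modules $q^{-d}\mathbb Z$ with $d\ge1+\dots+n$. Tensor it with $\operatorname{Def}(\mathcal H_n)$ and note that $\binom n2-\binom{n+1}2=-n$. ∎

For $C\subset\{1,\dots,n\}$, put $c=\max C$, with $c=0$ if $C$ is empty. Let $\mathcal H_C$ be obtained from the subcategory generated by the $B_{s_i}$, $i\notin C$, by inverting $x_1\cdots x_c$. If $C$ is the set of partial sums of $a_1,\dots,a_r$ and $b=n-c$, then
$$\mathcal H_C=\mathcal H^\pm_{a_1}\otimes\dots\otimes\mathcal H^\pm_{a_r}\otimes\mathcal H_b.$$
Restriction and localisation make $D_C=\operatorname{Def}(\mathcal H_C)$ a cube. By Lemma 3.3(a), a strictly commuting model is (2) with unlocalised source and localised coefficients.

**Proposition 4.5.** *The total fibre of $C\mapsto D_C$ is $\Gamma_{(e_1,\dots,e_n)}\operatorname{Def}(\mathcal H_n)$. For $n\geq1$ it therefore vanishes in degree zero.*

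*Proof.* Let $F(C)$ be the total fibre of the face $\{C\cup C':C'\subset\{c+1,\dots,n\}\}$. In this proof $e_1,\dots,e_b\in O_b$ refer to the last $b$ variables. We show by induction on $b$ that $F(C)\to D_C$ identifies $F(C)$ with $\Gamma_{(e_1,\dots,e_b)}D_C$. The case $b=0$ is trivial.

For $0\le a\le b$, let $F_a$ be the total fibre over $C'\subset\{c+a+1,\dots,n\}$, and let $J_a=(e_{a+1},\dots,e_b)$. Thus $F_b=D_C$ and $F_0=F(C)$. With $C_a=C\cup\{c+a\}$, there are fibre sequences
$$F_{a-1}\to F_a\to F(C_a).$$
We show $F_a=\Gamma_{J_a}D_C$ by descending induction on $a$.

In $O'=O_a^\pm\otimes O_{b-a}$, the ideal $J_a$ defines, set-theoretically, the locus where the last $b-a$ variables vanish. By the two induction hypotheses, $F_a\to F(C_a)$ is therefore the map $\Gamma_{J_a}D_C\to\Gamma_{J_a}D_{C_a}$. It suffices to show that this map is localisation at $e_a$, since its fibre is then $\Gamma_{J_{a-1}}D_C$.

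Let $\rho\in O'$ be the resultant of the two groups of variables, and put $O''=O'[\rho^{-1}]$. Then $O''$ is étale over $O_b$, the element $\rho$ is a unit modulo $J_a$, and $O''/J_a=(O_b/J_a)[e_a^{-1}]$. By étale excision for local cohomology, it is enough to prove
$$D_C\otimes_{O_b}O''\simeq D_{C_a}[\rho^{-1}].\tag{4}$$

In $\mathcal H_C\otimes_{O_b}O''$ the unit splits into summands $\epsilon_I$. Here $I\subset\{1,\dots,b\}$ is an $a$-element subset recording which variables belong to the first group. Identify their endomorphism rings by order-preserving relabelling within each group.

If $sI\ne I$, the four components of $B_s$ involving $I$ and $sI$ become identity bimodules. If $sI=I$, the component $\epsilon_IB_s\epsilon_I$ becomes $B_{s'}$ for a simple reflection $s'\in S_a\times S_{b-a}$. So all the $\epsilon_I$ are connected by invertible objects, and the corner at $I=\{1,\dots,a\}$ is $\mathcal H_{C_a}[\rho^{-1}]$. Lemma 3.3 now gives (4). ∎

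## 5. Lifting the Laurent category

We first record a rigidity statement, used to compare gradings and block sums. Let $A=\mathbb Q[x_1^{\pm1},\dots,x_n^{\pm1}]$. Consider the strict monoidal category whose objects are words in a given set of simple reflections, and whose morphisms are all $A$-bimodule maps between the corresponding products of the $B_s$.

**Lemma 5.1.** *An additive strict monoidal automorphism $\Phi$ of this category that fixes the objects, the dots and $\operatorname{End}(1)=A$ is the identity.*

*Proof.* Extend scalars to the fraction field $Q$ of $A$. Then $B_s=Q\oplus Q_s$, and $\Phi$ fixes this decomposition and the identification of the first summand with the unit. For two words with the same product in $W$, it multiplies the canonical isomorphism between the corresponding products of the $Q_s$ by a scalar $u$. It suffices to show $u=1$ for each Coxeter relation.

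For $ss=1$, let $\alpha=x_i-x_{i+1}$ be the root. Apply $\Phi$ to the map $B_sB_s\to A$ given by $f\otimes g\otimes h\mapsto f\frac{g-sg}{\alpha}h$. The result sends $1$ to $(1-u)/\alpha$, which must lie in $A$. The same holds for $u^{-1}$, using $\Phi^{-1}$. So $u=(x_i/x_{i+1})^k$. The two canonical maps $Q_sQ_sQ_s\to Q_s$ agree, so $u=s(u)$ and $k=0$.

For a braid relation, take the standard map $\phi:B_sB_t\cdots\to B_tB_s\cdots$ with $\phi(1)=1$. By the previous case, $\Phi$ fixes all components of $\phi$ between proper subwords.

The target of $\phi$ is the coordinate ring of a union of tori indexed by subwords. The function $\Phi(\phi)(1)$ equals $u$ on the torus of the full word and $1$ on the others. Using $\Phi^{-1}$ as well, $u$ is a unit of $A$. The torus of the full word meets the others along at least two distinct root subtori, and $u=1$ on both. Hence $u=1$. ∎

**Proposition 5.2.** *There are lifts $\mathbb H_n^\pm$ of $\mathcal H_n^\pm$, with coherently associative monoidal functors $\mathbb H_a^\pm\otimes\mathbb H_b^\pm\to\mathbb H_{a+b}^\pm$ lifting the standard inclusions.*

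*Proof.* **The ambient category.** Let $K=U(n)$, and let $p:\tilde K\to K$ be the central $\mathbb Z$-extension obtained by choosing a logarithm of the determinant. Sheaves of spectra on locally compact spaces, with $!$-pushforward, form a symmetric monoidal functor [Vol]. So sheaves on $\tilde K$ form a monoidal category under convolution, and the central $\mathbb Z$ makes it linear over graded spectra.

Let $\mathcal A_n$ be the subcategory of sheaves locally constant on the preimages of the Bruhat strata $K\cap BwB$. By the Iwasawa decomposition, $\tilde K=\tilde G/S$ with $S=\mathbb R_{>0}^nU$ contractible. Thus $\mathcal A_n$ is the category of $\tilde G$-equivariant monodromic kernels on $\tilde G/S$, and convolution is composition of kernels. So $\mathcal A_n$ is monoidal.

Its unit is $\exp_!\omega_{\mathfrak t}$, where $\mathfrak t$ is the Lie algebra of the compact torus and $\omega$ is the dualising sheaf. Translation of $\mathfrak t$ by the $i$-th coordinate coweight is an endomorphism $x_i$ of the unit. It has degree 1 for the appropriate choice of generator of $\mathbb Z$.

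**Finiteness.** Each stratum has a contractible universal cover $j_w:C_w\to\tilde K$. The object $\delta_w=\Sigma^{-\ell(w)}j_{w!}\omega$ corepresents a shift of the costalk at a point of the stratum. After triangulating, costalks are finite limits of stalks. So the $\delta_w$ are compact generators, and the compact objects are those whose stalks are perfect over the spherical group rings of the strata. Mapping spectra between compact objects are bounded below and commute with $-\otimes\mathbb Z$.

With integer coefficients, $p_!$ is a monoidal functor to the sheaves in (EE), because $G/U\to G/S$ has contractible fibres. For compact $X$,
$$\bigoplus_d\mathrm{HOM}(X,Y)_d=R\!\operatorname{Hom}(p_!X,p_!Y).$$
Over $\mathbb S$, a convolution of compact objects has bounded-below stalks, which become perfect over $\mathbb Z$ by (EE). It is therefore compact.

**The generators.** For $n=2$, (EE) gives
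$$\mathrm{HOM}(1,\Sigma\delta_s)\otimes\mathbb Z\cong R^\pm/(x_1-x_2).$$
Its degree-zero part is $\mathbb Z$. By Hurewicz, a generator lifts to a map $1\to\Sigma\delta_s$. Let $\Xi\to1$ be its fibre. Then $p_!\Xi\otimes\mathbb Z$ is the tilting sheaf.

Block sum gives associative closed embeddings $\tilde K_a\times_{\mathbb Z}\tilde K_b\to\tilde K_{a+b}$. These induce coherently associative, fully faithful monoidal functors $\mathcal A_a\otimes\mathcal A_b\to\mathcal A_{a+b}$. Use them to define $\Xi_i\in\mathcal A_n$ from $\Xi$. Let $\mathbb H^\pm_n$ be the additive monoidal category that the $\Xi_i$ generate, with half-integral shifts adjoined. A product $\Xi_{i_1}\cdots\Xi_{i_k}$ is a direct image along Kitchloo's map $K_{i_1}\times_T\cdots\times_TK_{i_k}\to K$, pulled back to $\tilde K$.

**Identification.** By (EE), the mapping spectra between these products have discrete integral homology, so they are connective. Their reductions form the Laurent Bott–Samelson category, with a grading $\deg'$ that agrees with the standard grading on the $x_i$ and the dots.

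Apply Lemma 5.1 to the rational automorphism $2^{\deg'}\circ2^{-\deg}$. It shows that the two gradings agree. So $\mathbb H_n^\pm$ lifts $\mathcal H_n^\pm$.

Block sum preserves the generating objects, the dots and the variables. By Lemma 5.1, its reduction is the standard inclusion. The associativity isomorphisms also agree, since they are the identity on generating objects. ∎

## 6. Proof of Theorem B

**The extension step.** For $n\ge1$, the map
$$\operatorname{Lift}_{\mathcal H_n}(\mathbb S)\longrightarrow\lim_{\emptyset\ne C\subset\{1,\dots,n\}}\operatorname{Lift}_{\mathcal H_C}(\mathbb S)\tag{5}$$
has nonempty connected fibres.

To see this, note that its relative tangent spectrum is the total fibre of the cube of spectra in Lemma 3.2. The terms $\operatorname{Def}(\mathcal H_C)_0$ contribute nothing, by Proposition 4.5. In the cube $\mathrm{END}_{\mathcal H_C}(1)=R[(x_1\cdots x_{\max C})^{-1}]$, adding $1$ to $C$ is an isomorphism unless $C=\emptyset$. So the relative tangent spectrum is $\Sigma(R[x_1^{-1}]/R)_0\otimes M$. It is connective, and Lemma 3.1 applies.

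**The induction.** We need a coherent point in the target of (5). Let $\mathcal P$ be the disjoint union, over $n\geq0$, of the posets of subsets of $\{1,\dots,n\}$. Write its elements as *types* $(a_1,\dots,a_r;b)$ of size $n$, as in §4. The types with $b=0$ form a monoidal poset $\mathcal P^\pm$ under concatenation, which acts on $\mathcal P$ from the left.

Put $\mathcal L(\tau)=\operatorname{Lift}_{\mathcal H_\tau}(\mathbb S)$. With respect to Day convolution, tensor product makes $\mathcal L|_{\mathcal P^\pm}$ an algebra and $\mathcal L$ a left module over it. Proposition 5.2 gives an algebra map $\mathbf 1\to\mathcal L|_{\mathcal P^\pm}$ from the terminal functor. So $\mathcal L$ is a $\mathbf 1$-module.

Define three functors on $\mathcal P$, each a point on the indicated types and empty elsewhere:

- $U_b$, on types whose last entry is at most $b$;
- $h_b$, on types of size $b$;
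- $\partial h_b$, on types of size $b$ other than $(;b)$.

The free module $\mathbf 1\otimes h_b$ is a point on the types having a suffix of size $b$, and is empty elsewhere. Indeed, the indexing poset of the Day colimit has a terminal object in the first case and is empty in the second. The same description holds for $\mathbf1\otimes\partial h_b$, with the suffix $(;b)$ excluded. Checking each type, we obtain a pushout of modules
$$U_b=U_{b-1}\sqcup_{\mathbf 1\otimes\partial h_b}(\mathbf 1\otimes h_b).$$

The module $U_0$ is free on the empty type, so the trivial lift gives a module map $U_0\to\mathcal L$. The space of extensions from $U_{b-1}$ to $U_b$ is a fibre of $\operatorname{Map}(h_b,\mathcal L)\to\operatorname{Map}(\partial h_b,\mathcal L)$. This is the map (5) for $n=b$. So an extension exists at each stage and is unique up to homotopy.

We obtain lifts $\mathbb H_n$ of $\mathcal H_n$ such that the induced lift of $\mathcal H_a^\pm\otimes\mathcal H_b$ is $\mathbb H_a^\pm\otimes\mathbb H_b$.

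**The singular category.** Consider the restriction $\operatorname{Lift}_{\mathcal B_n}\to\operatorname{Lift}_{\mathcal H_n}$. By Lemmas 3.2 and 3.3(b), its relative tangent spectrum is $\Sigma^2\big(\bigoplus_{\lambda\ne(1^n)}R^\lambda\big)_0\otimes M$. By Lemma 3.1, $\mathbb H_n$ extends to a lift $\mathbb B_n$, uniquely up to equivalence. This proves Theorem B. ∎

The last argument also applies to $\mathcal B_a^\pm$ and to $\mathcal B_a^\pm\otimes\mathcal B_b$. Its uniqueness part gives an equivalence of lifts
$$\big(\mathbb B_{a+b}|_{\mathcal B_a\otimes\mathcal B_b}\big)[(x_1\cdots x_a)^{-1}]\simeq\mathbb B_a^\pm\otimes\mathbb B_b.\tag{6}$$

## 7. Proof of Theorem A

Fix $N$, and let $n=mN$ and $\Lambda=(N^m)$.

### 7.1. Evaluating closed webs

**Proposition 7.1.** *There is an exact graded monoidal functor $\mathcal F_m$ from $\operatorname{Perf}\mathbb B_n(\Lambda,\Lambda)$ to finite graded spectra. It sends objects of $\mathbb B_n(\Lambda,\Lambda)$ to wedges of $0$-spheres. It kills every object factoring through a composition with a part greater than $N$.*

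*Proof.* Let $\mathcal I$ consist of the objects factoring through some $\lambda$ with $\ell_\lambda>\ell_\Lambda$. By Lemma 4.1, the monoidal Verdier quotient by $\mathcal I$ is generated by its unit. After idempotent completion it is therefore $\operatorname{Perf}\mathcal E$, where $\mathcal E$ is the graded $E_2$-ring of endomorphisms of the unit [HA, §4.8.5]. By (1), $\mathcal E$ is connective, and $\mathcal E\otimes\mathbb Z$ is the analogous ring for $\mathcal B_n$.

We claim that $\mathcal E$ is non-negative with $\mathcal E_0=\mathbb S$. By Hurewicz we may check this over $\mathbb Z$. Let $G'=\bigoplus_{\ell_\lambda>\ell_\Lambda}G_\lambda$, and form the cofibre sequence in $\mathcal Z$
$$P=G'\otimes_{\mathrm{END}(G')}\mathrm{HOM}(G',1)\to1\to Q.$$
Then $\mathrm{HOM}(G',Q)=0$. By Proposition 4.3(c) and (3), $Q_\Lambda$ is right orthogonal to $\mathcal I$. By Proposition 4.3(a), $P_\Lambda$ is built from $\mathcal I$. Hence
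$$\mathcal E\otimes\mathbb Z=\mathrm{HOM}(1_\Lambda,Q_\Lambda)=\operatorname{cofib}\big(q^{-\ell_\Lambda}\mathrm{HOM}(G_\Lambda,P)\to R^\Lambda\big).$$
Now $\mathrm{HOM}(G',1)$ lies in degrees greater than $\ell_\Lambda$. By Proposition 4.3(b), so does $\mathrm{HOM}(G_\Lambda,P)$. Thus $\mathcal E\otimes\mathbb Z$ agrees with $R^\Lambda$ in degrees at most zero, which proves the claim.

Projection to degree zero is consequently an $E_2$-map $\mathcal E\to\mathbb S$. Let $\mathcal F_m$ be the quotient functor followed by $-\otimes_{\mathcal E}\mathbb S$. By Lemma 4.1 it sends objects of $\mathbb B_n(\Lambda,\Lambda)$ to wedges of $0$-spheres.

For a word in the $E_i,F_i$, the number of spheres is computed by the commutation procedure in Lemma 4.1. The same procedure computes the scalar by which the word acts on the highest weight vector of the irreducible $\mathfrak{gl}_n$-module of highest weight $\Lambda$. No weight of that module has an entry greater than $N$. This proves the last assertion. ∎

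### 7.2. The spectrum

The ladders for cups and caps lift uniquely to $\mathbb B_n$, whose homotopy category is $\mathcal B_n$.

A Rickard complex $V$ is invertible, so $\mathrm{END}(V)\cong R^\lambda$ is discrete. Its lifts to bounded-below modules form a deformation problem with tangent spectrum $\Sigma\,\mathrm{END}(V)_0\otimes M$. By Lemma 3.1 it has a unique lift, which is perfect.

Multiplying these lifts gives a lift $\mathbb C_m(D)$ of $C_m(D)$. Define
$$Y_m(D)=\mathcal F_m\mathbb C_m(D),\qquad \mathcal X_N^j(D)=\text{the Spanier–Whitehead dual of }Y_m(D)_{j/2}.$$
The functor $\mathcal F_m\otimes\mathbb Z$ factors through $\bar{\mathcal B}_n$ and sends $1_\Lambda$ to $\mathbb Z$. By the uniqueness statement in (QR), $Y_m(D)\otimes\mathbb Z$ is the Khovanov–Rozansky complex.

For an uncoloured braid closure, each crossing is a shifted cone of one map between webs, and its lift is the shifted cone of a lifted map. The product of these arrows is a coherent cube. Applying $\mathcal F_m$ gives a cube of wedges of spheres whose homology is the cube of resolutions. This proves (1) for diagrams.

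### 7.3. Independence of the diagram

Let $\bar{\mathbb B}_n$ be the image of $\mathbb B_n$ in the Verdier quotient by all objects factoring through a part greater than $N$. By (1), its mapping spectra are connective and its homotopy category is $\bar{\mathcal B}_n$. Base change gives a monoidal *reduction* functor $\operatorname{Perf}\bar{\mathbb B}_n\to K^b(\bar{\mathcal B}_n)$, which is Bondarko's weight complex functor [Bon]. By Proposition 7.1, $\mathcal F_m$ descends to $\operatorname{Perf}\bar{\mathbb B}_n(\Lambda,\Lambda)$.

We use the following observation.

$(*)$ *Suppose the reduction of $X\in\operatorname{Perf}\bar{\mathbb B}_n$ is isomorphic to an object $P\in\bar{\mathcal B}_n$. Then that isomorphism lifts to an equivalence $P\simeq X$.*

Indeed, by Hurewicz $X$ is connective and $\pi_0\mathrm{HOM}(P,X)$ is unchanged by reduction. So the isomorphism lifts to a map, whose cofibre has zero reduction and hence vanishes.

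In particular, if $S$ is a diagram consisting only of crossings, then $\mathbb C_m(S)$ is invertible, with inverse given by the inverse diagram.

Two sliced diagrams of a link are related by finitely many moves of four kinds: exchanging the heights of distant pieces, straightening a zigzag, sliding a strand across a cup or cap, and the Reidemeister moves. Choose $m$ large enough for all of them.

In each move, one side has the form $SP$ or $PS$, with $S$ consisting only of crossings and $P$ crossingless. Say it is $SP$, and call the other side $T$. By (QR), the reduction of $\mathbb C_m(S)^{-1}\mathbb C_m(T)$ is isomorphic to the single web $C_m(P)$. By $(*)$,
$$\mathbb C_m(T)\simeq\mathbb C_m(S)\,\mathbb C_m(P),$$
and this equivalence can be chosen to lift any given chain homotopy equivalence. The case $PS$ is symmetric. Hence $Y_m(D)\simeq Y_m(D')$ for any two diagrams of a link and all large $m$.

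### 7.4. Independence of $m$

Consider the full subcategory of $\mathbb B_{N+n}$ on the objects $1_{(N)}\boxtimes X$ with $X\in\mathcal B_n(\Lambda,\Lambda)$. Take its Verdier quotient by those with $X\in\mathcal I$, and let $\mathcal E'$ be the endomorphism ring of the unit. By (1), $\mathcal E'\otimes\mathbb Z=O_N\otimes(\mathcal E\otimes\mathbb Z)$. So $\mathcal E'$ is non-negative with $\mathcal E'_0=\mathbb S$, and it has a unique graded augmentation.

By uniqueness of the lifts of the slices, $\mathbb C_{m+1}(D)$ can be formed in $\mathbb B_{N+n}|_{\mathcal B_N\otimes\mathcal B_n}$. It thus defines a perfect $\mathcal E'$-module $Y'$. The functor $\mathcal F_{m+1}$ kills $1_{(N)}\boxtimes\mathcal I$ and sends the unit to $\mathbb S$. Therefore
$$Y_{m+1}(D)=Y'\otimes_{\mathcal E'}\mathbb S.$$

Let $A=\mathrm{END}(1_{(N)})$ in $\mathbb B_N^\pm$, so that $A\otimes\mathbb Z=O_N^\pm$. Apply (6), followed by $\mathrm{id}\otimes\mathcal F_m$. This gives a graded ring map $\mathcal E'\to A$. Again by uniqueness of the lifts of the slices, it gives an equivalence
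$$Y'\otimes_{\mathcal E'}A\simeq A\otimes Y_m(D)$$
lifting the evident one over $\mathbb Z$.

The map $\mathcal E'\to A$ factors through the augmented ring $A^+=A_{\ge0}\times_{A_0}\mathbb S$. Put $Y^+=Y'\otimes_{\mathcal E'}A^+$. We have maps
$$Y_{m+1}(D)\longleftarrow Y^+\longrightarrow A\otimes Y_m(D).$$
Over $\mathbb Z$, they are the maps obtained by tensoring $Y_m(D)$ with $\mathbb S\leftarrow A^+\to A$.

The cofibre of $A^+\to A$ is connective with free homology in homological degree zero, so it is a wedge of $0$-spheres. Hence there is a retraction $A\to A^+$ of graded spectra. The resulting map $Y^+\to A^+\otimes Y_m(D)$ is a homology isomorphism, and so an equivalence. The composite
$$Y_m(D)\to A^+\otimes Y_m(D)\simeq Y^+\to Y_{m+1}(D)$$
induces the identity of $KR_N(D)$, so it too is an equivalence. Together with §7.3, this proves that $\mathcal X_N^j$ is a link invariant.

### 7.5. The remaining properties

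**(2)** Stacking closed diagrams gives their split union, and $\mathcal F_m$ is monoidal. This proves the product formula.

The adjoint of a cup is the reflected cap up to a grading shift, and conversely. The adjoint of a crossing is its inverse. So the dual of $\mathbb C_m(D)$ is, up to a grading shift, the complex of the reversed mirror diagram. Monoidal functors preserve duals. The shift is zero, by comparison of graded Euler characteristics.

**(3)** Births, deaths and saddles are morphisms between crossingless webs in $\bar{\mathcal B}_n$, so they lift to $\bar{\mathbb B}_n$. The maps for isotopy moves lift by §7.3. Compose these lifts, apply $\mathcal F_m$ and dualise.

**(4)** We first find a coloured knot $K$ such that $KR_N(K)$ has a summand $\mathbb Z/2$. For $N=2$, take the trefoil.

For $N\ge4$, take the right-handed trefoil coloured 2. Wang [Wan, Theorem 1.1 and §1.3] identifies its homology, as an abelian group, with the cohomology of a manifold. One component of that manifold is
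$$M=U(N)/(\Delta U(2)\times U(N-4)).$$
Use the fibration $V_4(\mathbb C^N)\to M\to BU(2)$, with $H^*(BU(2))=\mathbb Z[y,z]^{S_2}$. The four exterior generators of the fibre transgress, up to sign, to
$$f_k=\sum_{a+b=k}(a+1)(b+1)y^az^b,\qquad N-3\le k\le N.$$
Let $k$ be the odd member of $\{N-3,N-2\}$. Products of two exterior generators have degree at least $4N-12>2k$. So $H^{2k}(M)$ is the group of symmetric polynomials of degree $k$ modulo $f_k$, and also modulo $(y+z)f_{k-1}$ when $N$ is odd.

The polynomial $f_k$ is divisible by 2, and the coefficient of $yz^{k-1}$ in $f_k/2$ is odd. When $N$ is odd, $k\ge3$ and the coefficient of $y^3z^{k-3}$ in $f_k/2$ is even, while every coefficient of $(y+z)f_{k-1}$ is odd. So $f_k/2$ and $(y+z)f_{k-1}$ are then independent modulo 2. In both cases the 2-primary torsion of $H^{2k}(M)$ is exactly $\mathbb Z/2$.

Thus there is a homogeneous class $u\in H^*(\mathcal X_N(K);\mathbb F_2)$ with $\mathrm{Sq}^1u\ne0$. Take the split union of $r$ copies of $K$. By (2) and the Cartan formula, $\mathrm{Sq}^r(u^{\otimes r})$ has the nonzero Künneth component $(\mathrm{Sq}^1u)^{\otimes r}$. This completes the proof of Theorem A. ∎

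## References

- [Abe] N. Abe, *A bimodule description of the Hecke category*, Compos. Math. 157 (2021).
- [ARV] P. Achar, S. Riche, C. Vay, *Mixed perverse sheaves on flag varieties for Coxeter groups*, Canad. J. Math. 72 (2020).
- [Bon] M. Bondarko, *Weight structures vs. t-structures; weight filtrations, spectral sequences, and complexes*, J. K-Theory 6 (2010).
- [Cau] S. Cautis, *Clasp technology to knot homology via the affine Grassmannian*, Math. Ann. 363 (2015).
- [DGLM] A. Dranowski, M. Guo, A. Lauda, A. Manion, *Spectral 2-actions, foams, and frames in the spectrification of Khovanov arc algebras*, arXiv:2402.11368.
- [EE] J. N. Eberhardt, A. Eteve, *Universal Koszul duality for Kac–Moody groups*, arXiv:2408.14716.
- [GHS] A. Gainutdinov, J. Haferkamp, C. Schweigert, *Davydov–Yetter cohomology, comonads and Ocneanu rigidity*, arXiv:1910.06094.
- [GHW] E. Gorsky, M. Hogancamp, P. Wedrich, *Derived traces of Soergel categories*, IMRN (2022).
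- [GR] D. Gaitsgory, N. Rozenblyum, *A Study in Derived Algebraic Geometry*, Vol. I, AMS, 2017.
- [HA], [SAG] J. Lurie, *Higher Algebra*; *Spectral Algebraic Geometry*.
- [HKK] P. Hu, D. Kriz, I. Kriz, *Field theories, stable homotopy theory and Khovanov homology*, Topology Proc. 48 (2016).
- [HKS] P. Hu, I. Kriz, P. Somberg, *Derived representation theory of Lie algebras and stable homotopy categorification of $sl_k$*, arXiv:1810.10503.
- [JLS] D. Jones, A. Lobb, D. Schütz, *An $\mathfrak{sl}_n$ stable homotopy type for matched diagrams*, Adv. Math. 356 (2019).
- [Kel] B. Keller, *On the cyclic homology of exact categories*, J. Pure Appl. Algebra 136 (1999).
- [Kit] N. Kitchloo, *Symmetry breaking and link homologies I*, arXiv preprint, October 2019.
- [KL] M. Khovanov, A. Lauda, *A categorification of quantum $\mathfrak{sl}(n)$*, Quantum Topol. 1 (2010).
- [KR] M. Khovanov, L. Rozansky, *Matrix factorizations and link homology*, Fund. Math. 199 (2008).
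- [KW] V. Krushkal, P. Wedrich, *$\mathfrak{gl}(2)$ foams and the Khovanov homotopy type*, arXiv:2101.05785.
- [LLS] T. Lawson, R. Lipshitz, S. Sarkar, *Khovanov homotopy type, Burnside category and products*, Geom. Topol. 24 (2020).
- [LS] R. Lipshitz, S. Sarkar, *A Khovanov stable homotopy type*, J. Amer. Math. Soc. 27 (2014).
- [LW] N. Libedinsky, G. Williamson, *Standard objects in 2-braid groups*, arXiv:1205.4206.
- [PT] S. Pimenov, A. Toledo, *Tensor-Hochschild complex*, arXiv:2505.14545.
- [QR] H. Queffelec, D. Rose, *The $\mathfrak{sl}_n$ foam 2-category*, Adv. Math. 302 (2016), arXiv:1405.5920.
- [RW] L.-H. Robert, E. Wagner, *A closed formula for the evaluation of foams*, Quantum Topol. 11 (2020).
- [Tay] J. Taylor, *Universal monodromic tilting sheaves*, arXiv:2305.03033.
- [Vol] M. Volpe, *The six operations in topology*, arXiv:2110.10212.
- [Wan] J. Wang, *Colored $\mathfrak{sl}(N)$ homology and $SU(N)$ representations*, arXiv:2211.08409.
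- [Wed] P. Wedrich, *Exponential growth of colored HOMFLY-PT homology*, Adv. Math. 353 (2019).
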